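\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Instability of the support for the Rankine vortex\\ and other stable vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Rankine vortex is nonlinearly stable in $L^1$ under the 2D Euler equations. We prove that it is unstable in the Hausdorff distance: there are smooth, simply connected patches which fill the unit disc up to an arbitrarily small area and later leave the disc of radius $1.09$. If the vorticity may take values in $[0,6]$, or if the patch may start in the disc of radius $2.42$, then the support of an arbitrarily small perturbation leaves any prescribed ball. Escape from every ball also occurs near every compactly supported, radially decreasing vortex. As a consequence, the support condition in the variational stability theory of vortex patches is not propagated by the flow, for the disc and for annuli with a small hole. The proof places inside the vortex two rings of small elliptical vortices whose rotation frequency oscillates slowly. Repeated resonance with these rings carries a fluid particle outward.
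\end{abstract}

\tableofcontents

\section{Introduction}

Stability theorems for planar vortices control integral norms of the vorticity, and such norms do not tell where a very small amount of vorticity goes. We study this question for the Euler equations on $\R^2=\mathbb C$,
\begin{equation}\label{eq:Euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\psi,\qquad \psi=G\omega:=\frac1{2\pi}\log|\cdot|*\omega ,
\end{equation}
where $\nabla^\perp=(-\partial_2,\partial_1)$. We write $B_r$ for the open disc of radius $r$ about the origin.

The Rankine vortex $\mathbf 1_{B_1}$ is stable in $L^1$ for all time \cite{WP,SV}. For Kirchhoff ellipses, Kelvin waves and annuli, the known theorems \cite{Tang,Wan,CJ} apply only while the support of the solution stays in a certain disc $B_{\bar r}$. Choi and Jeong \cite{CJ} verified this condition for Kelvin waves on any finite time interval, for perturbations which start in a smaller disc and are small depending on the length of the interval. Can a small perturbation, initially localized at the vortex, move far from it if one waits long enough? The most basic case is the disc, from which the Kelvin waves bifurcate. We obtain the following answers.

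\medskip
\textit{Instability of the support} (Theorem \ref{thm:A}). Patches contained in the unit disc, and arbitrarily close to it, can move a fixed distance out of it.

\smallskip
\textit{Escape from every ball} (Theorem \ref{thm:B}). Within nonnegative vorticities obeying a fixed upper bound, this distance can be made arbitrarily large.

\subsection{Main results}

A set or function is $m$-fold symmetric if it is invariant under the rotation by $2\pi/m$. Put
\[
s_\sharp=3-2\sqrt2=(1+\sqrt2)^{-2},\qquad r_\sharp=(1-s_\sharp)^{-1/2}=\Big(\frac{1+\sqrt2}2\Big)^{1/2}=1.098\ldots
\]

\begin{theorem}[Instability of the support]\label{thm:A}
Let $0\le r_1<\sqrt2-1$ and $A_*=\{r_1\le|z|<1\}$. For any integer $m\ge1$, any $\delta>0$ and any $R<r_\sharp\sqrt{1-r_1^2}$, there is an $m$-fold symmetric, simply connected domain $A_0$ with $C^\infty$ boundary such that
\[
A_0\subset B_1,\qquad \|\mathbf 1_{A_0}-\mathbf 1_{A_*}\|_{L^1}\le\delta,
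\]
and the solution $\mathbf 1_{A(t)}$ of \eqref{eq:Euler} satisfies $A(T)\not\subset B_R$ for some $T>0$.
\end{theorem}

Here $r_\sharp\sqrt{1-r_1^2}>1$. When $r_1=0$, the Hausdorff distance between $A(t)$ and $B_1$ is $O(\delta^{1/2})$ at $t=0$ and at least $R-1$ at $t=T$.

\begin{theorem}[Escape from every ball]\label{thm:B}
Let $m\ge1$ be an integer and let $\delta,R>0$.
\begin{enumerate}
\item[(i)] For any $r'>1+\sqrt2$, there is an $m$-fold symmetric, simply connected domain $A_0\subset B_{r'}$ with $C^\infty$ boundary such that $\|\mathbf 1_{A_0}-\mathbf 1_{B_1}\|_{L^1}\le\delta$ and $A(T)\not\subset B_R$ for some $T>0$.
\item[(ii)] Let $\omega_\circ\not\equiv0$ be bounded, radial, nonincreasing and zero outside $B_1$. There is an $m$-fold symmetric $\omega_0\in C_c^\infty(B_1)$ with
\[
0\le\omega_0\le\max\Big\{\|\omega_\circ\|_{L^\infty},\ \frac6\pi\int\omega_\circ\Big\},\qquad \|\omega_0-\omega_\circ\|_{L^1}\le\delta,
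\]
such that $\supp\omega(T)\not\subset B_R$ for some $T>0$.
\end{enumerate}
\end{theorem}

\begin{remark}[The support condition]
For the annulus $A_*$, the variational principle in the appendix of \cite{CJ} requires the support to lie in $B_{\bar r}$, where $\bar r$ is less than a critical radius $r^*$ which tends to $1$ as $r_1\to0$. By Theorem \ref{thm:A}, for every annulus with a small hole this condition fails in finite time for some arbitrarily small perturbations, with any prescribed rotational symmetry. For $m$-fold Kelvin waves near the disc, the critical radius solves $(1-\frac1m)(r^2-1)=\log r^2$ and is less than $r_\sharp$ when $m\ge11$. For these $m$, the condition of \cite{CJ} fails in the same way at the disc itself.
\end{remark}

\begin{remark}[What is not proved]
Our method needs a radial background. It does not treat a fixed Kelvin wave of positive amplitude, and it does not decide whether Kelvin waves or annuli are $L^1$ stable for all time without the support condition. The data depend on $R$, so we do not obtain one solution with unbounded support. The domains $A_0$ have thin, deep slits, so that $\partial A_0$ is not close to the circle. We do not claim that the constants $r_\sharp$, $1+\sqrt2$ and $6$ are optimal. They all come from the largest adverse shear, $s_\sharp$, in which a steady elliptical patch of unit vorticity exists.
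\end{remark}

Both theorems follow from one statement about \emph{step vortices}
\[
\omega_*=\sum_{j=1}^N\gamma_j\mathbf 1_{B_{R_j}},\qquad 0<R_1<\dots<R_N,\qquad \int\omega_*>0 .
\]
Let $\psi_*=G\omega_*$, let $\Omega(r)=\psi_*'(r)/r$ be the angular velocity, and let $s(r)=r\Omega'(r)$ be the shear. We call an interval $[a,b]\subset(0,R_N)\setminus\{R_1,\dots,R_N\}$ \emph{admissible} for the amplitudes $\gamma_+>0>\gamma_-$ if, for all $r\in[a,b]$,
\begin{gather}
s(r)\ne0,\qquad s(r)/\gamma_\pm>-s_\sharp,\label{H1}\\
\gamma_j\big(\Omega(R_j)-\Omega(r)\big)>0,\qquad j=1,\dots,N.\label{H2}
\end{gather}

\begin{proposition}[Resonant transport]\label{prop:transport}
Let $[a,b]$ be admissible and let $R_N<\rho_1<\rho_2$ satisfy $\Omega([\rho_1,\rho_2])\subset\Omega((a,b))$. For any $m\ge1$ and $\delta>0$ there is an $m$-fold symmetric $\omega_0$ with the following properties. It takes only the values of $\omega_*$ and the two values $\omega_*(a)+\gamma_\pm$, it is supported in $B_{R_N+\delta}$, and $\|\omega_0-\omega_*\|_{L^1}\le\delta$. Some particle trajectory of the corresponding solution starts in $B_{\rho_1}$ and leaves $\overline{B_{\rho_2}}$ in finite time.
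\end{proposition}

The proof has three ingredients. The first is a pair of rings of small vortices, of opposite signs, placed in the layer $a<|z|<b$. The rings drift together across the streamlines, so their rotation frequency varies by a fixed amount however weak they are. The second is an exponentially accurate description of this motion, together with an energy estimate which justifies it over many oscillations. The third is the selection of a particle which is pushed outward each time the rings pass through its own rotation frequency.

\subsection{Previous works on stability and confinement}

The $L^1$ stability of the disc is due to Wan and Pulvirenti \cite{WP} and Sideris and Vega \cite{SV}. For radially decreasing vortices see \cite{MP,CL}. Near the disc, perimeter growth for all time was proved by Drivas, Elgindi and Jeong \cite{DEJ}, and for a simply connected patch by Brownfield \cite{Br}. These are results on shearing along the streamlines, and the long arms in \cite{Br} are already present in the data. Our theorems concern transport across the streamlines.

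For nonnegative vorticity, the radius of the support is $O(t^{1/3})$ by Marchioro \cite{Ma}, $O((t\log t)^{1/4})$ by Iftimie, Sideris and Gamblin \cite{ISG}, and $O(t^{1/4})$ by Cao, Fan and Wang \cite{CFW}. The work closest to ours is that of Fan, Guo and Luo \cite{FGL}. For every $R$ they construct a smooth, simply connected patch in $B_1$ whose diameter exceeds $R$ at some time. Their patch is concentrated near point vortices, with a concentration chosen after $R$. It is therefore far from the disc, and the construction gives no lower bound for its area. After rescaling, Theorem \ref{thm:B}(i) gives such patches with area greater than $1/2$. Thus no time-independent confinement bound follows from the circulation, the maximum and the initial support of the vorticity, even if the distance to a stable vortex is also small. Because we keep the amplitude fixed, the point vortex approximation used in \cite{FGL} is not available: our small vortices feel a strain comparable to their own vorticity.

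Several tools come from earlier work. Steady ellipses in a shear and their linear stability are due to Moore and Saffman \cite{MS}; see also \cite{Ki}. The drift of an opposite pair around a central vortex is a relative of the self-similar motion of three point vortices, which Zbarsky \cite{Zb} realized in the Euler equations. Lemma \ref{lem:slow} follows the standard iteration for analytic slow--fast systems \cite{Ne,Mac}. The coercivity argument in \S\ref{sub:stab} is a time-dependent version of the variational method of \cite{Tang,Wan,CJ}. Scattering at a resonance is classical \cite[Chapter 6]{AKN}. The device of repeatedly stretching an arc of passive particles and selecting a subarc also appears in \cite{FGL}.

\subsection*{Organization of the paper}
In \S\ref{sec:prelim} we recall some facts on the Euler equations and compute the linearizations at an ellipse and at a step vortex. The solutions with oscillating frequency are constructed in \S\ref{sec:osc}. Proposition \ref{prop:transport} and the two theorems are proved in \S\ref{sec:transport}. Each of the last two sections opens with an outline.

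\section{Preliminaries}\label{sec:prelim}

\subsection{Two-dimensional incompressible Euler}

Bounded, compactly supported data give unique global solutions \cite{Yu,MB}. The velocity is log-Lipschitz and
\begin{equation}\label{eq:vel}
\|\nabla G\omega\|_{L^\infty}\le C\|\omega\|_{L^1}^{1/2}\|\omega\|_{L^\infty}^{1/2}.
\end{equation}
We use the area-preserving coordinates $J=|z|^2/2$, $\vartheta=\arg z$, in which particles obey $\dot J=-\partial_\vartheta\psi$ and $\dot\vartheta=\partial_J\psi$. The quantities
\[
E[\omega]=\frac12\int\omega\,G\omega,\qquad I[\omega]=\int J\omega
\]
are conserved. If $(K,\alpha)$ are fixed coordinates preserving area and orientation, then the set $\{K<f(t,\alpha)\}$ is transported by $\nabla^\perp\Phi$ exactly when
\begin{equation}\label{eq:graph}
\partial_tf=-\partial_\alpha\big[\Phi(f(t,\alpha),\alpha)\big].
\end{equation}

We write $\av{F}{D}$ for the mean of $F$ over $D$. By antisymmetry of the kernel, $\av{\nabla G\mathbf 1_D}{D}=0$. We also use two classical facts of potential theory. If $\partial D$ is a $C^2$ embedded curve, then $\nabla G\mathbf 1_D$ is Lipschitz, and the single layer potential of a $C^1$ density on $\partial D$ is Lipschitz. The bounds are uniform over compact sets of such curves.

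\begin{lemma}\label{lem:weak}
Let $\omega_0^n$ be uniformly bounded, supported in a fixed ball, and weak-$*$ convergent to $\omega_0$. Then the flow maps converge locally uniformly on $[0,\infty)\times\R^2$.
\end{lemma}

\begin{proof}
The velocities are uniformly bounded and uniformly log-Lipschitz, so the flows and their inverses are locally equicontinuous. Let $Z_t$ be the limit of a subsequence. It preserves area, and along this subsequence $\omega^n(t)$ converges weak-$*$ to $\omega_0\circ Z_t^{-1}$. Hence the velocities converge locally uniformly for each $t$, and $Z_t$ is the flow of a solution with datum $\omega_0$. Uniqueness identifies the limit.
\end{proof}

\begin{lemma}\label{lem:analytic}
Let $z(\alpha)$ be a $C^4$ embedding of the circle, bounding $D$. The map $z\mapsto(\nabla G\mathbf 1_D)\circ z$ is real analytic from $C^4$ to $C^3$.
\end{lemma}

\begin{proof}
Orient the curve positively. By Green's formula,
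\[
\big[(\partial_1-i\partial_2)G\mathbf 1_D\big](z(\alpha))=\frac i{4\pi}\int_0^{2\pi}\frac{\bar z(\alpha)-\bar z(\alpha')}{z(\alpha)-z(\alpha')}\,z'(\alpha')\,d\alpha'.
\]
Divide the numerator and the denominator by $e^{i\alpha}-e^{i\alpha'}$. Both become bounded real-linear functions of $z\in C^4$ with values in the Banach algebra $C^3(\mathbb T^2)$, and the denominator is invertible in this algebra.
\end{proof}

At points off the curve, $G\mathbf 1_D$ is clearly analytic jointly in the curve and the point.

\subsection{Ellipses in a shear}\label{sub:ellipse}

Let $\gamma\neq0$ and $s/\gamma>-s_\sharp$. The function $\lambda(\lambda-1)/(\lambda+1)$ has positive derivative on $(\sqrt2-1,\infty)$ and maps this interval onto $(-s_\sharp,\infty)$. So there is a unique $\lambda>\sqrt2-1$, analytic in $s$, with
\begin{equation}\label{eq:MS}
\frac s\gamma=\frac{\lambda(\lambda-1)}{\lambda+1}.
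\end{equation}
Introduce area-preserving coordinates $(K,\alpha)$ by
\begin{equation}\label{eq:chart}
\zeta=\zeta_1+i\zeta_2=\sqrt{2K}\,\big(\lambda^{-1/2}\cos\alpha+i\lambda^{1/2}\sin\alpha\big).
\end{equation}
Inside the ellipse $\{K<1/2\}$, its own potential is $(\lambda\zeta_1^2+\zeta_2^2)/(2+2\lambda)$ plus a constant. Thus \eqref{eq:MS} gives
\begin{equation}\label{eq:steady}
\gamma G\mathbf 1_{\{K<1/2\}}+\frac s2\zeta_1^2=\gamma\mu K+\mathrm{const}\quad\text{for }K\le\frac12,\qquad \mu:=\frac\lambda{1+\lambda},
\end{equation}
and the ellipse is steady in the shear. For the sets $\{K<1/2+f\}$, the linearization of \eqref{eq:graph} is
\begin{equation}\label{eq:linell}
\partial_tf=-\gamma\,\partial_\alpha(\mu+S_\lambda)f,\qquad S_\lambda f(\alpha)=\frac1{2\pi}\int_0^{2\pi}\log|\zeta(\alpha)-\zeta(\alpha')|\,f(\alpha')\,d\alpha',
\end{equation}
where $\zeta(\alpha)$ denotes \eqref{eq:chart} at $K=1/2$.

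Put $\kappa=(\lambda-1)/(\lambda+1)\in(1-\sqrt2,1)$. Then $\zeta(\alpha)-\zeta(\alpha')$ is a constant multiple of
\[
(e^{i\alpha}-e^{i\alpha'})\big(1+\kappa e^{-i(\alpha+\alpha')}\big).
\]
Expanding the logarithm, we see that $\cos n\alpha$ and $\sin n\alpha$, $n\ge1$, are eigenfunctions of $S_\lambda$ with eigenvalues $-(1\pm(-\kappa)^n)/(2n)$. Let $\Pi$ be the projection onto the Fourier modes $|n|\ge2$. We obtain
\begin{equation}\label{eq:gap}
-\int h\,S_\lambda h\le\mu'\int h^2\quad\text{if }h=\Pi h,\qquad \mu':=\frac{1+\kappa^2}4<\frac{1+\kappa}2=\mu .
\end{equation}
The operator $S_\lambda$ is the sum of a convolution with an $L^1$ function and an operator with smooth kernel, so it is compact on $C^4$. By \eqref{eq:gap} and the Fredholm alternative, $\mu+S_\lambda$ is invertible on $\Pi C^4$.

\subsection{Circular interfaces}\label{sub:circle}

From now on $\omega_*$, $[a,b]$ and $\gamma_\pm$ are fixed and admissible. Let $c_*>0$ be the minimum of the left side of \eqref{H2} over $j$ and $r$. Fix a multiple $q$ of $m$ with
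\begin{equation}\label{eq:q}
q\,c_*\ge\sum_j\gamma_j^2 .
\end{equation}
For $g=(g_1,\dots,g_N)$ with Fourier modes in $q\mathbb Z\setminus\{0\}$, and $r\in[a,b]$, define
\[
Sg(z)=\sum_j\frac{\gamma_j}{2\pi}\int_0^{2\pi}\log|z-R_je^{i\vartheta}|\,g_j(\vartheta)\,d\vartheta,\qquad
(L_rg)_j=\big(\Omega(R_j)-\Omega(r)\big)g_j+Sg\big|_{|z|=R_j}.
\]
The Fourier coefficient of order $n\ne0$ of $Sg$ on the circle $|z|=\rho$ is
\[
-\frac1{2|n|}\sum_j\gamma_j\,\mathsf g(\rho,R_j)^{|n|}\,\hat g_j(n),\qquad \mathsf g(\rho,\rho'):=\frac{\min(\rho,\rho')}{\max(\rho,\rho')}.
\]
Hence \eqref{eq:q} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:gap0}
-\sum_j\gamma_j\int g_j\,Sg\big|_{|z|=R_j}\,d\vartheta\le\frac{c_*}2\sum_j\int g_j^2\,d\vartheta .
\end{equation}
Together with \eqref{H2}, this shows that $L_r$ is injective. As above, it is then invertible in $C^4$.

For $x=(r,\varphi)$ with $r\in[a,b]$, put
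\begin{equation}\label{eq:V0}
V^{\rm pt}(z)=\frac1{2\pi}\log\Big|\frac{z^q-r^q}{z^q-r^qe^{iq\varphi}}\Big|,\qquad g^0=-L_r^{-1}\big(V^{\rm pt}|_{|z|=R_j}\big)_j,\qquad V^0=V^{\rm pt}+Sg^0 .
\end{equation}
This is the field of two opposite rings of point vortices, together with the linear response of the interfaces. The function $g^0$ is bounded in $C^4$, and $V^0$ is bounded in $C^2$ on compact subsets of $\{|z|>R_N\}$, uniformly in $r\in[a,b]$ and $\varphi\in\R$.

\begin{lemma}\label{lem:nonconst}
If $0<\varphi<2\pi/q$ and $\rho>R_N$, then $V^0$ is not constant on the circle $|z|=\rho$.
\end{lemma}

\begin{proof}
Write the Fourier coefficient of order $q$ of $V^0$ on $|z|=\rho$ as $-\frac1{4\pi}(1-e^{-iq\varphi})v(\rho)$. Since $(\Omega(R_j)-\Omega(r))g_j^0=-V^0|_{|z|=R_j}$, we have
\[
v(\rho)=\mathsf g(\rho,r)^q+\sum_j\frac{\gamma_j}{2q(\Omega(R_j)-\Omega(r))}\,\mathsf g(\rho,R_j)^q\,v(R_j)\qquad(\rho\ne r).
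\]
By \eqref{H2} and \eqref{eq:q}, the fractions are positive and their sum is at most $1/2$. The Neumann series gives $v(R_j)>0$ for all $j$, and then $v(\rho)>0$.
\end{proof}

\section{Vortices with oscillating frequency}\label{sec:osc}

\subsection{Outline of the construction}

Throughout, $\eps>0$ is small and $\nu=\eps^2$. Write $\varpi(J)=\Omega(\sqrt{2J})=(4\pi J)^{-1}\int\omega_*$ for the angular velocity outside $B_{R_N}$. Fix a compact interval $\cJ\subset(R_N^2/2,\infty)$ which contains $[\rho_1^2/2,\rho_2^2/2]$ in its interior and satisfies $\varpi(\cJ)\subset\Omega((a,b))$. This section proves the following.

\begin{proposition}\label{prop:key}
There are a compact rectangle $\cK\subset[a,b]\times(0,2\pi/q)$, a smooth vector field $X^0=(X^0_r,X^0_\varphi)$ on $\cK$, and a compact interval $\Sigma$ containing $\varpi(\cJ)$ in its interior, with the following property. For all small $\eps$ there are a $q$-fold symmetric solution $\omega(t)$ of \eqref{eq:Euler} and $C^1$ functions $x(t)=(r(t),\varphi(t))\in\cK$ and $\theta(t)\in\R$ on $[0,\nu^{-7/4}]$ such that, with $\sigma(t)=\Omega(r(t))$:
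\begin{enumerate}
\item[(i)] $\omega(0)$ takes only the values listed in Proposition \ref{prop:transport}, is supported in $B_{R_N+C\nu}$, and satisfies $\|\omega(0)-\omega_*\|_{L^1}\le C\nu$.
\item[(ii)] $\dot x=\nu X^0(x)+O(\eps^3)$ and $\dot\theta=\sigma+O(\nu)$.
\item[(iii)] For $J\in\cJ$,
\[
\psi(t,J,\vartheta)=\psi_*+\nu V^\eps\big(x(t),J,\vartheta-\theta(t)\big)+O(\nu^2)\quad\text{in }C^1_{J,\vartheta},
\]
where $V^\eps\to V^0$ in $C^2(\cK\times\cJ\times\mathbb T)$ as $\eps\to0$.
\item[(iv)] $\sigma(0)\notin\Sigma$, and every time interval on which $\sigma\notin\Sigma$ has length at most $C/\nu$. Whenever $\sigma(t)\in\Sigma$, the number $\mathsf c(x):=\Omega'(r)X^0_r(x)$ satisfies, at $x=x(t)$,
\begin{equation}\label{eq:fast}
|\mathsf c(x)|\ge1+2\sup_{\cK\times\cJ\times\mathbb T}|\varpi'\,\partial_\vartheta V^0| .
\end{equation}
\end{enumerate}
\end{proposition}

The solution consists of $\omega_*$, with slightly deformed interfaces, and two rings of $q$ vortices of diameter about $\eps$ and circulation about $\pm\nu$. The rings have almost the same radius $r$ and differ by the angle $\varphi$. The variables $x=(r,\varphi)$ move at speed $\nu$, while the shapes of all the curves have frequencies of order one. In \S\ref{sub:slow} we find shapes, depending on $x$, which solve the equations up to an error $e^{-c/\nu}$. In \S\ref{sub:stab} we show that errors grow at most like $e^{C\nu t}$. This suffices for the $O(1/\eps)$ oscillations, of total duration $O(\nu^{-3/2})$, that we need later. The motion of $x$ is read off from the energy in \S\ref{sub:motion}.

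We now fix the remaining parameters. Choose $a<a'<b'<b$ with $\varpi(\cJ)\subset\Omega((a',b'))$, and set
\[
U(r)=\frac12\int_{a'}^r|\Omega'(\rho)|(\rho^2-r_0^2)\,d\rho ,
\]
where $r_0\in(a',b')$ is determined by $U(b')=0$. Then $U<0$ on $(a',b')$, $U>0$ on $[a,b]\setminus[a',b']$, and $U'$ vanishes only at $r_0$. Choose $a'<a''<r_0<b''<b'$ with $\varpi(\cJ)\subset\Omega((a'',b''))$, and put
\[
\Sigma=\Omega([a'',b'']),\qquad k=\Lambda\operatorname{sgn}\Omega'(a),\qquad \cK=[a,b]\times[\varphi_0,2\pi/q-\varphi_0].
\]
The large constant $\Lambda$ and the small constant $\varphi_0$ will be chosen in \S\ref{sub:motion}. We write $C_0$ for constants independent of $\Lambda$, $\varphi_0$ and $\eps$. All other constants may depend on $\Lambda$ and $\varphi_0$, but not on $\eps$ or $t$.

\subsection{Equations in moving frames}

The two rings have circulations $\Gamma_+=\nu$ and $\Gamma_-=-\nu(1+k\nu)$ per vortex. Put $\eps_\pm=\eps\,(\Gamma_\pm/(\pi\nu\gamma_\pm))^{1/2}$. We consider $q$-fold symmetric vorticities
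\begin{equation}\label{eq:form}
\omega=\sum_{j=1}^N\gamma_j\mathbf 1_{e^{i\theta_+}D_j}+\sum_\pm\sum_{l=1}^q\gamma_\pm\mathbf 1_{e^{2\pi il/q}P_\pm},\qquad P_\pm=e^{i\theta_\pm}(r_\pm+\eps_\pm D_\pm),
\end{equation}
where $|D_j|=\pi R_j^2$, and $D_\pm$ has area $\pi$ and centroid $0$. This form is preserved by \eqref{eq:Euler}. Let $\psi_\pm=\psi-\gamma_\pm G\mathbf 1_{P_\pm}$ be the part of the stream function not generated by $P_\pm$. The centroid of $P_\pm$ moves according to
\begin{equation}\label{eq:centroid}
\dot r_\pm+ir_\pm\dot\theta_\pm=e^{-i\theta_\pm}\av{\nabla^\perp\psi_\pm}{P_\pm}.
\end{equation}
The sets $D_j$ are transported by $\nabla^\perp\Phi_0$, and $D_\pm$ by $\nabla^\perp\Phi_\pm$, where
\begin{equation}\label{eq:Phi}
\Phi_0=\psi(e^{i\theta_+}\,\cdot\,)-\dot\theta_+J,\qquad
\Phi_\pm=\gamma_\pm G\mathbf 1_{D_\pm}+Q_\pm-\zeta\cdot\av{\nabla Q_\pm}{D_\pm}.
\end{equation}
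Here $Q_\pm(\zeta)$ is the function
\[
\eps_\pm^{-2}\psi_\pm\big(e^{i\theta_\pm}(r_\pm+\eps_\pm\zeta)\big)-\tfrac12\dot\theta_\pm|\zeta|^2
\]
with its Taylor polynomial of degree one at $\zeta=0$ removed. Indeed, the change of variables determines $\Phi_\pm$ up to a linear function, and the linear function is fixed by the requirement that the centroid of $D_\pm$ stay at $0$.

Next we parametrize a family of such vorticities. Let $\cY^l$ be the space of $y=(g_1,\dots,g_N,f_+,f_-)\in C^l(\mathbb T)^{N+2}$ such that each $g_j$ has Fourier modes in $q\mathbb Z\setminus\{0\}$ and $f_\pm=\Pi f_\pm$. For small $f=\Pi f$, the implicit function theorem gives a unique small $\tilde f=f+c_1\cos\alpha+c_2\sin\alpha$ with
\begin{equation}\label{eq:center}
\int_0^{2\pi}(1+2\tilde f)^{3/2}e^{i\alpha}\,d\alpha=0 .
\end{equation}
It is analytic in $f$, and $\tilde f=f+O(\|f\|^2)$. Let $\lambda_\pm(r)$ solve \eqref{eq:MS} with $s=s(r)$ and $\gamma=\gamma_\pm$, which is possible by \eqref{H1}. For $x=(r,\varphi)$, define $\omega[x,y]$ by \eqref{eq:form} with $\theta_+=0$, $\theta_-=\varphi$, $r_+=r$ and
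\[
D_j=\{J<R_j^2/2+\nu g_j(\vartheta)\},\qquad D_\pm=\{K<1/2+\tilde f_\pm(\alpha)\},
\]
where \eqref{eq:chart} is used with $\lambda=\lambda_\pm(r)$. By \eqref{eq:center}, $D_\pm$ has centroid $0$. It remains to specify $r_-$. We have
\begin{gather*}
I[\omega[x,y]]=I[\omega_*]+\frac q2(\Gamma_+r^2+\Gamma_-r_-^2)+q\nu^2\iota,\\
\iota:=\frac1{2q}\sum_j\gamma_j\int g_j^2\,d\vartheta+\sum_\pm\frac{\gamma_\pm\eps_\pm^4}{2\eps^4}\int_{D_\pm}|\zeta|^2\,d\zeta .
\end{gather*}
We define $r_-$ by
\begin{equation}\label{eq:rminus}
(1+k\nu)r_-^2=r^2+\nu(kr_0^2+2\iota),\quad\text{so that}\quad r_-^2-r^2=\nu\big(2\iota-k(r^2-r_0^2)\big)+O(\nu^2).
\end{equation}
With this choice, $I[\omega[x,y]]$ does not depend on $(x,y)$.

For the vorticity $\omega[x,y]$, let $\dot r_\pm$, $\dot\theta_\pm$, $\Phi_0$, $\Phi_\pm$ be given by \eqref{eq:centroid} and \eqref{eq:Phi}. Define $\Theta$, $X$, $F_\pm$ and $Y=(Y_1,\dots,Y_N,Y_+,Y_-)$, as functions of $(x,y,\eps)$, by
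\begin{gather*}
\Theta=\dot\theta_+,\qquad \nu X=(\dot r_+,\ \dot\theta_--\dot\theta_+),\qquad \nu Y_j=-\partial_\vartheta\big[\Phi_0|_{\partial D_j}\big],\\
F_\pm=-\partial_\alpha\Big[\Big(\Phi_\pm-\frac{\lambda_\pm'(r)\,\dot r_+}{2\lambda_\pm(r)}\,\zeta_1\zeta_2\Big)\Big|_{\partial D_\pm}\Big],\qquad Y_\pm=\Pi F_\pm .
\end{gather*}
The term with $\zeta_1\zeta_2$ is the stream function of the motion of the coordinates \eqref{eq:chart}. By \eqref{eq:graph}, $Y_j$ and $F_\pm$ are the rates of change of $g_j$ and $\tilde f_\pm$ required by the Euler equations. Since $\nabla^\perp\Phi_\pm$ preserves the area and the centroid of $D_\pm$, the function $F_\pm$ has mean zero and satisfies the linearization of \eqref{eq:center}. It is therefore determined by its projection:
\begin{equation}\label{eq:FY}
F_\pm=D\tilde f(f_\pm)\,Y_\pm .
\end{equation}

\begin{lemma}\label{lem:field}
Let $y^0(x)=(g^0(x),0,0)$. The maps $\Theta$, $X$ and $Y$, the last with values in $\cY^3$, extend real analytically to a neighborhood of $\{(x,y^0(x),0):x\in\cK\}$ in $\R^2\times\cY^4\times\R$. In this neighborhood,
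\begin{equation}\label{eq:Q}
\Theta=\Omega(r)+O(\nu),\qquad Q_\pm=\tfrac12s(r)\zeta_1^2+O(\eps)\quad\text{in }C^2_{\rm loc}.
\end{equation}
Moreover $Y(x,y^0(x),0)=0$, the derivative $D_yY(x,y^0(x),0):\cY^4\to\cY^3$ is invertible, and $X^0(x):=X(x,y^0(x),0)$ satisfies
\begin{equation}\label{eq:X0}
\Big|X_r^0+\frac q{4\pi r}\cot\frac{q\varphi}2\Big|+\Big|X^0_\varphi+\frac{\Lambda U'(r)}r\Big|\le C_0 .
\end{equation}
\end{lemma}

\begin{proof}
The interfaces and the $2q$ small vortices stay at a positive distance from each other as $\eps\to0$. Away from $P_\pm$, its potential is $\frac{\Gamma_\pm}{2\pi}\av{\log|z-e^{i\theta_\pm}(r_\pm+\eps_\pm\zeta)|}{D_\pm}$, which is analytic up to $\eps=0$ and is $O(\nu)$. Hence $\psi_\pm$ is analytic in the point and in $(x,y,\eps)$, and equals $\psi_*+O(\nu)$, on a fixed disc about the centroid. With Lemma \ref{lem:analytic} for the action of each curve on itself, we see that $\Theta$, $Q_\pm$, $F_\pm$, $\nu X$ and $\nu Y_j$ are analytic.

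Since $D_\pm$ has centroid $0$, \eqref{eq:centroid} and \eqref{eq:rminus} give $\dot r_\pm=O(\nu)$ and $\dot\theta_\pm=\Omega(r)+O(\nu)$. Thus $\nu X$ vanishes to second order at $\eps=0$. So does $\nu Y_j$, because the interfaces depend on $\nu g$ and the small vortices contribute $O(\nu)$. Therefore $X$ and $Y_j$ are analytic. The Hessian of $\psi_*$ has radial entry $\Omega+s$ and tangential entry $\Omega$, which gives \eqref{eq:Q}.

At $\eps=0$ we have $Y_j=-\partial_\vartheta\big[(L_rg)_j+V^{\rm pt}|_{|z|=R_j}\big]$, while $Y_\pm$ depends only on $(r,f_\pm)$ and describes a patch in the shear $s(r)$. By \eqref{eq:steady} and \eqref{eq:V0}, $Y$ vanishes at $y^0$. Its derivative there is block diagonal, with blocks $-\partial_\vartheta L_r$ and $-\gamma_\pm\partial_\alpha(\mu_\pm+S_{\lambda_\pm})$. These are invertible by \S\ref{sub:ellipse} and \S\ref{sub:circle}.

To prove \eqref{eq:X0}, we list the terms of order $\nu$ in \eqref{eq:centroid}. The averaging of $\nabla^\perp\psi_*$ over an ellipse, the field $Sg^0$, and the other vortices of the same ring contribute at most $C_0$. The opposite ring acts on $P_+$ through $-\frac1{2\pi}\log|z^q-r^qe^{iq\varphi}|$. At $z=r$ this gives radial velocity $-\frac q{4\pi r}\cot\frac{q\varphi}2$ and angular velocity $-\frac q{4\pi r^2}$. The corresponding angular velocity of $P_-$ is $\frac q{4\pi r^2}$. Finally, by \eqref{eq:rminus},
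\[
\lim_{\eps\to0}\frac{\Omega(r_-)-\Omega(r)}\nu=\frac{\Omega'(r)}{2r}\big(2\iota-k(r^2-r_0^2)\big)=-\frac{\Lambda U'(r)}r+\frac{\Omega'(r)\,\iota}r,
\]
and $|\iota|\le C_0$ at $(x,y^0(x),0)$.
\end{proof}

\subsection{An exponentially accurate slow manifold}\label{sub:slow}

Let $\cK_\rho$ denote the $\rho$-neighborhood of $\cK$ in $\mathbb C^2$.

\begin{lemma}\label{lem:slow}
There are $\rho,c>0$ such that for small $\eps$ there is a holomorphic map $\bar y$ on $\cK_\rho$, with values in the complexification of $\cY^4$ and real on $\cK$, satisfying
\[
\|\bar y-y^0\|_{\cY^4}\le C\eps,\qquad \big\|Y(x,\bar y,\eps)-\nu D\bar y\;X(x,\bar y,\eps)\big\|_{\cY^3}\le e^{-c/\nu}\qquad\text{on }\cK_\rho .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:field}, the analytic implicit function theorem and compactness, there are $\rho>0$ and a holomorphic map $\mathcal S(x,v,\eps)$, defined for $x\in\cK_{4\rho}$, $\|v\|_{\cY^3}<\rho$ and $|\eps|<\rho$, with
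\[
Y(x,\mathcal S(x,v,\eps),\eps)=v,\qquad \mathcal S(x,0,0)=y^0(x).
\]
It is real for real arguments. Decreasing $\rho$, we may assume that $\mathcal S$ is bounded and Lipschitz, and that so are $X$ and $Y$ on its range. We suppress $\eps$ and set
\[
y_0=\mathcal S(x,0),\qquad y_{n+1}=\mathcal S\big(x,\nu Dy_n\,X(x,y_n)\big).
\]
Let $\rho_n=2\rho-nM\nu$ with $M\ge1$, and $d_n=\sup_{\cK_{\rho_n}}\|y_{n+1}-y_n\|$. Then $d_0\le C\nu$. Suppose that $d_j\le2^{-j}d_0$ for $j\le n$ and that $\rho_{n+1}\ge\rho$. Cauchy's estimate gives $\|Dy_{j+1}-Dy_j\|\le d_j/(M\nu)$ on $\cK_{\rho_{j+1}}$. So $Dy_n$ and $Dy_{n+1}$ are bounded on $\cK_{\rho_{n+1}}$, uniformly in $n$, $M$ and $\eps$. Hence $y_{n+2}$ is defined there, and
\[
d_{n+1}\le C\nu\Big(\frac{d_n}{M\nu}+d_n\Big)\le\frac{d_n}2
\]
if $M$ is a large constant and $\eps$ is small. Take $\bar y=y_n$ with $n=\lfloor\rho/(M\nu)\rfloor$. The expression to be estimated equals $Y(x,y_n)-Y(x,y_{n+1})=O(2^{-n}\nu)$.
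\end{proof}

A bar will indicate a quantity computed for $\bar\omega(x):=\omega[x,\bar y(x)]$; thus we have $\bar D_j$, $\bar D_\pm$, $\bar r_-$, $\bar Q_\pm$, $\bar\Phi_0$, $\bar\Phi_\pm$, $\bar X$ and $\bar\Theta$. It no longer denotes conjugation or closure. By Cauchy's estimate, the $x$-derivatives of $\bar y-y^0$ are also $O(\eps)$ on $\cK$. Lemma \ref{lem:slow} and \eqref{eq:FY} have two consequences.
\begin{itemize}
\item[(S1)] If $x$ moves with velocity $\nu\bar X(x)$, the normal velocities of $\partial\bar D_j$ and $\partial\bar D_\pm$ equal the normal components of $\nabla^\perp\bar\Phi_0$ and $\nabla^\perp\bar\Phi_\pm$, respectively, up to $O(e^{-c/\nu})$.
\item[(S2)] The restrictions of $\bar\Phi_0$ to $\partial\bar D_j$ and of $\bar\Phi_\pm$ to $\partial\bar D_\pm$ are constant up to $O(\nu)$ in $C^4$.
\end{itemize}

\subsection{Stability of the slow manifold}\label{sub:stab}

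Let $\omega(t)$ be the solution of \eqref{eq:Euler} with
\[
\omega(0)=\bar\omega(a',\pi/q).
\]
Write it in the form \eqref{eq:form}, and put $\theta=\theta_+$ and $x=(r_+,\theta_--\theta_+)$. From now on unbarred quantities refer to $\omega(t)$, and barred ones are evaluated at $x(t)$.

We group the curves into three blocks $\ell\in\{0,+,-\}$. Block $0$ contains the $N$ interfaces, and each block $\pm$ contains one curve. To treat them together, we write $(K,\alpha)$ also for $(J,\vartheta)$. If $\bar D_i=\{K<\bar K_i(\alpha)\}$, we use near $\partial\bar D_i$ the normal coordinate $\xi=K-\bar K_i(\alpha)$. Define
\begin{gather*}
W_i=\mathbf 1_{D_i}-\mathbf 1_{\bar D_i},\qquad w_\ell=\sum_{i\text{ in block }\ell}\gamma_iW_i,\\
n_\ell^2=\sum_{i\text{ in block }\ell}\iint|W_i||\xi|\,d\xi\,d\alpha,\qquad \cN^2=n_0^2+\nu^2(n_+^2+n_-^2).
\end{gather*}
Each $W_i$ has integral zero and has the sign of $\xi$. The first moments of $W_\pm$ vanish.

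\begin{lemma}\label{lem:stab}
Let $T\le\nu^{-7/4}$. Suppose that on $[0,T]$ we have $x(t)\in\cK$, and that each $\partial D_i$ lies in the tube $|\xi|\le\nu$ about $\partial\bar D_i$. If $\eps$ is small, then on $[0,T]$ each $\partial D_i$ lies in the tube $|\xi|\le e^{-c/\nu}$, and
\[
\big\|\omega(t,e^{i\theta}\,\cdot\,)-\bar\omega(x(t))\big\|_{L^1}+|\dot x-\nu\bar X|+|\dot\theta-\bar\Theta|\le e^{-c/\nu},
\]
for some $c>0$ independent of $T$ and $\eps$.
\end{lemma}

\begin{proof}
By continuity in time, $W_i$ is supported in the tube $|\xi|\le\nu$. In particular $\cN\le C\nu$. Let $h_i^+(\alpha)$ and $h_i^-(\alpha)$ be the integrals of $|W_i|$ over $\xi>0$ and $\xi<0$, and put $h_i=h_i^+-h_i^-$. Since $|W_i|\le1$, we have $(h_i^+)^2+(h_i^-)^2\le2\int|W_i||\xi|\,d\xi$. Summing over a block gives
\begin{equation}\label{eq:bathtub}
\sum_i\|h_i\|_{L^2}^2\le2n_\ell^2,\qquad \sum_i\|h_i^++h_i^-\|_{L^2}^2\le4n_\ell^2,\qquad \|w_\ell\|_{L^1}\le Cn_\ell .
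\end{equation}

\medskip\noindent\underline{Step 1: Errors in the fields.}
In the original variables, the shape error of a small vortex has $L^1$ norm $O(\nu n_\pm)=O(\cN)$, diameter $O(\eps)$, and vanishing moments of orders $0$ and $1$. Its integral against any $C^2$ function is therefore $O(\nu\cN)$ times the $C^2$ norm. Also $\int Jw_0=O(\nu\cN)$, because $J=R_j^2/2+O(\nu)$ on the support of $W_j$. Now $I[\omega(t)]=I[\omega(0)]=I[\bar\omega(x(t))]$. Hence $\Gamma_-(r_-^2-\bar r_-^2)=O(\nu\cN)$, that is,
\[
|r_--\bar r_-|\le C\cN .
\]
It follows that $\|\omega(t,e^{i\theta}\cdot)-\bar\omega\|_{L^1}\le C\cN$. It also follows that, in the frame rotated by $\theta$, the potential of each small vortex differs from its barred counterpart by $O(\nu\cN)$ in $C^2$, on bounded sets at a fixed distance from that vortex. Adding $Gw_0$, we get $\psi_\pm-\bar\psi_\pm=O(\cN)$ in $C^2$ near $P_\pm$. In the mean \eqref{eq:centroid}, the shape error contributes $O(\nu\cN)/|P_\pm|=O(\cN)$. So the velocities of both centroids differ from the barred ones by $O(\cN)$, and
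\begin{equation}\label{eq:mod}
|\dot x-\nu\bar X|+|\dot\theta-\bar\Theta|+\|Q_\pm-\bar Q_\pm\|_{C^2_{\rm loc}}\le C\cN .
\end{equation}

By \eqref{eq:Phi}, the sets of block $\ell$ are transported by a field of the form
\begin{equation}\label{eq:split}
\nabla^\perp(\bar\Phi_\ell+\Phi_\ell'+Gw_\ell)+\mathsf U_\ell .
\end{equation}
For $\ell=0$ we take $\mathsf U_0=0$, and then $\Phi_0'=-(\dot\theta-\bar\Theta)J+O(\nu\cN)$ in $C^2$ near the interfaces. For $\ell=\pm$ we take the constant vector
\[
\mathsf U_\pm=\av{\nabla^\perp\bar Q_\pm}{\bar D_\pm}-\av{\nabla^\perp\bar Q_\pm}{D_\pm},
\]
and then $\Phi_\pm'=O(\cN)$ in $C^2_{\rm loc}$. By \eqref{eq:Q} and the vanishing moments, $|\mathsf U_\pm|\le C\eps n_\pm$.

Let $e_i$ be the normal velocity of $\partial\bar D_i(x(t))$ minus the normal component of $\nabla^\perp(\bar\Phi_\ell+\Phi'_\ell)$. The interfaces depend on $x$ only through $\nu\bar g$, and the normal component of $\nabla^\perp J$ on them is $O(\nu)$. So (S1) and \eqref{eq:mod} give
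\begin{equation}\label{eq:e}
|e_j|\le C(\nu\cN+e^{-c/\nu}),\qquad |e_\pm|\le C(\cN+e^{-c/\nu}).
\end{equation}
Each $e_i$ has integral zero over $\partial\bar D_i$, since $|\bar D_i|$ is constant.

\medskip\noindent\underline{Step 2: A coercive functional.}
On a fixed neighborhood of each curve of block $\ell$, set
\[
\Psi_\ell(K,\alpha)=\bar\Phi_\ell(K,\alpha)-\bar\Phi_\ell(\bar K_i(\alpha),\alpha),
\]
and extend $\Psi_\ell$ to the plane with a cutoff. It vanishes on the curves and is bounded in $C^{1,1}$. Define
\[
\cE_\ell=\int w_\ell\Psi_\ell+\frac12\int w_\ell\,Gw_\ell=\int w_\ell\Psi_\ell-\frac12\|\nabla Gw_\ell\|_{L^2}^2 .
\]
We claim that
\begin{equation}\label{eq:coercive}
\|\nabla Gw_\ell\|_{L^2}\le Cn_\ell,\qquad C^{-1}n_\ell^2\le\cE_\ell\le Cn_\ell^2 .
\end{equation}
In the tubes, $\Psi_0=(\Omega(R_j)-\Omega(r)+O(\eps))\xi$ and, by \eqref{eq:steady} and \eqref{eq:Q}, $\Psi_\pm=(\gamma_\pm\mu_\pm+O(\eps))\xi$. Hence
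\begin{equation}\label{eq:first}
\int w_0\Psi_0\ge(c_*-C\eps)n_0^2,\qquad \int w_\pm\Psi_\pm\ge(\gamma_\pm^2\mu_\pm-C\eps)n_\pm^2,
\end{equation}
and these integrals are at most $Cn_\ell^2$.

Let $\{K=K_i^0\}$ be the unperturbed circle or ellipse, and let $\varsigma_\ell$ be the sum over the block of the measures $\gamma_ih_i\,d\alpha$ on these curves. Choose a diffeomorphism $\mathsf T$ of the plane, $O(\eps)$-close to the identity in $C^1$, which sends $(K,\alpha)$ to $(K+\bar K_i(\alpha)-K_i^0,\alpha)$ near each of them. For a test function $\phi$, put $\phi_1=\phi\circ\mathsf T$. Then
\begin{align*}
\Big|\int w_\ell\phi-\int\phi_1\,d\varsigma_\ell\Big|
&=\Big|\sum_i\gamma_i\iint W_i\,\big(\phi_1(K_i^0+\xi,\alpha)-\phi_1(K_i^0,\alpha)\big)\,d\xi\,d\alpha\Big|\\
&\le C\sum_i\int(h_i^++h_i^-)\int_{|K-K_i^0|\le\nu}|\partial_K\phi_1|\,dK\,d\alpha\le C\eps\,n_\ell\|\nabla\phi\|_{L^2}.
\end{align*}
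Since $\|\nabla\phi_1\|_{L^2}\le(1+C\eps)\|\nabla\phi\|_{L^2}$, duality yields
\[
\|\nabla Gw_\ell\|_{L^2}\le(1+C\eps)\|\nabla G\varsigma_\ell\|_{L^2}+C\eps n_\ell .
\]
The functions $h_j$ are $q$-fold symmetric and have mean zero. By \eqref{eq:gap0} and \eqref{eq:bathtub}, $\|\nabla G\varsigma_0\|_{L^2}^2\le c_*n_0^2$. The function $h_\pm$ has mean zero. Its Fourier coefficients of order $\pm1$ are $O(\eps n_\pm)$, because $\iint W_\pm\sqrt{2K}e^{i\alpha}\,dK\,d\alpha=0$ and $\sqrt{2K}=1+O(\eps)$ in the tube. By \eqref{eq:gap} and \eqref{eq:bathtub}, $\|\nabla G\varsigma_\pm\|_{L^2}^2\le(2\gamma_\pm^2\mu_\pm'+C\eps)n_\pm^2$. Since $\mu_\pm'<\mu_\pm$ on $[a,b]$, these bounds and \eqref{eq:first} prove \eqref{eq:coercive}.

\medskip\noindent\underline{Step 3: The time derivative.}
We drop the index $\ell$, and write $v=\nabla^\perp(\bar\Phi+\Phi')$ and $\chi=\bar\Phi+\Phi'-\Psi$. By \eqref{eq:split} and the definition of $e_i$,
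\[
\partial_tw=-\operatorname{div}(vw)-\sum_i\gamma_i\operatorname{div}\big((\nabla^\perp Gw+\mathsf U)\mathbf 1_{D_i}\big)-\sum_i\gamma_ie_i\,\delta_{\partial\bar D_i}.
\]
We test this with $\Psi+Gw$. Since $\Psi=0$ on $\partial\bar D_i$, the integral over $\bar D_i$ of $\nabla\Psi$ against a divergence-free field vanishes. We also have
\begin{gather*}
\nabla^\perp Gw\cdot\nabla Gw=0,\qquad \nabla^\perp Gw\cdot\nabla\Psi=-\nabla^\perp\Psi\cdot\nabla Gw,\\
\int w\,\nabla Gw=0,\qquad \int_{\bar D_i}\nabla Gw=-\int w\,\nabla G\mathbf 1_{\bar D_i}.
\end{gather*}
The result is
\begin{equation}\label{eq:dE}
\begin{split}
\frac{d\cE}{dt}={}&\int w\,(\partial_t+v\cdot\nabla)\Psi+\int w\,\nabla^\perp\chi\cdot\nabla Gw\\
&-\sum_i\gamma_i\int_{\partial\bar D_i}e_i\,Gw+\mathsf U\cdot\int w\,\nabla\Big(\Psi-\sum_i\gamma_iG\mathbf 1_{\bar D_i}\Big).
\end{split}
\end{equation}
We estimate the four terms in order. By (S2) and $\cN\le C\nu$, on a fixed neighborhood of each curve $\chi$ is a constant plus $O(\nu)$ in $C^2$. Write $\|e\|$ for the maximum of $|e_i|$ over the block.

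The $x$-derivative of $G\mathbf 1_{\bar D_i}$ is a single layer potential. So $\partial_x\Psi$ is uniformly Lipschitz, and $\dot x=O(\nu)$ by \eqref{eq:mod}. Thus $(\partial_t+v\cdot\nabla)\Psi=\partial_t\Psi+\nabla^\perp\chi\cdot\nabla\Psi$ has Lipschitz constant $O(\nu)$ near the curves. On $\partial\bar D_i$ it equals $-e_i\partial_n\Psi$. Hence
\begin{equation}\label{eq:DPsi}
|(\partial_t+v\cdot\nabla)\Psi|\le C(\nu|\xi|+\|e\|)
\end{equation}
in the tubes, and the first term is $O(\nu n^2+\|e\|n)$.

In the second term, we subtract the constants from $\chi$ and cut it off, so that $\|\chi\|_{C^2(\R^2)}\le C\nu$. Integration by parts, with $w=\Delta Gw$, turns the term into $-\int\nabla\nabla^\perp\chi:(\nabla Gw\otimes\nabla Gw)=O(\nu n^2)$.

Since $e_i$ has integral zero, the trace and Poincar\'e inequalities bound the third term by $C\|e\|\|\nabla Gw\|_{L^2}\le C\|e\|n$.

The fourth term occurs only for $\ell=\pm$. In the tube, $\nabla(\Psi-\gamma_\pm G\mathbf 1_{\bar D_\pm})$ is an affine function of $\zeta$ plus $O(\eps)$, by \eqref{eq:Q} and (S2). The affine part integrates to zero against $w_\pm$. So the term is at most $C\eps n\cdot\eps n=C\nu n^2$.

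\medskip\noindent\underline{Step 4: Completion of the proof.}
Put $\cE_{\rm tot}=\cE_0+\nu^2(\cE_++\cE_-)$, which is comparable to $\cN^2$ and vanishes at $t=0$. By Step 3 and \eqref{eq:e},
\[
\Big|\frac d{dt}\cE_{\rm tot}\Big|\le C\nu\,\cE_{\rm tot}+Ce^{-c/\nu}.
\]
As $\nu T\le\nu^{-3/4}$, Gronwall's inequality gives $\cN\le e^{-c/\nu}$ with a smaller $c$. The asserted estimates now follow from Step 1. Finally, along a trajectory of \eqref{eq:split} on $\partial D_i$, \eqref{eq:DPsi} and \eqref{eq:vel} give
\[
\Big|\frac d{dt}\Psi\Big|\le C\nu|\Psi|+C\big(\|e\|+|\mathsf U|+n^{1/2}\big).
\]
Here $\Psi=0$ initially, and $|\Psi|$ is comparable to $|\xi|$ in the tube. Gronwall's inequality gives $|\xi|\le e^{-c/\nu}$, after decreasing $c$ once more.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}\label{sub:motion}

\noindent\underline{Step 1: The energy on the slow manifold.}
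We claim that there is a number $E_\eps$ such that, for $x\in\cK$ and $\eps$ small,
\begin{equation}\label{eq:energy}
\Big|\frac{E[\bar\omega(x)]-E_\eps}{q\nu^2}-H(x)\Big|\le C_0,\qquad H(x):=\Lambda U(r)-\frac1{2\pi}\log\sin\frac{q\varphi}2 .
\end{equation}
Write $\bar\omega=\omega_*+\omega_g+\omega_++\omega_-$, where $\omega_\pm$ are the two rings and $\omega_g$ comes from the displacement of the interfaces. In this step $O_0(\nu^2)$ denotes a term bounded by $C_0\nu^2$ for small $\eps$. Recall that $\bar y=y^0+O(\eps)$ and $\|y^0\|\le C_0$. Since $\bar g_j$ has mean zero, $\int\omega_g\psi_*=O_0(\nu^2)$. The integrals $\int\omega_gG\omega_g$ and $\int\omega_gG\omega_\pm$ are also $O_0(\nu^2)$. For the rings,
\begin{gather*}
E[\omega_\pm]=\frac{q\Gamma_\pm^2}{4\pi}\log\eps_\pm+O_0(\nu^2),\qquad
\int\omega_+G\omega_-=-\frac{q\nu^2}{2\pi}\log\Big(2r^q\sin\frac{q\varphi}2\Big)+o(\nu^2),\\
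\int(\omega_++\omega_-)\psi_*=q\big(\Gamma_+\psi_*(r)+\Gamma_-\psi_*(\bar r_-)\big)+O_0(\nu^2).
\end{gather*}
By \eqref{eq:rminus},
\[
\Gamma_+\psi_*(r)+\Gamma_-\psi_*(\bar r_-)=\nu^2k\Big(\tfrac12\Omega(r)(r^2-r_0^2)-\psi_*(r)\Big)+O_0(\nu^2).
\]
The $r$-derivative of $k(\frac12\Omega(r^2-r_0^2)-\psi_*)$ is $\Lambda U'$. This proves \eqref{eq:energy}.

\medskip\noindent\underline{Step 2: Choice of $\Lambda$ and $\varphi_0$.}
While the hypotheses of Lemma \ref{lem:stab} hold, $E[\bar\omega(x(t))]$ differs from the conserved quantity $E[\omega(t)]$ by $O(e^{-c/\nu})$. Since $H(x(0))=0$, we obtain
\begin{equation}\label{eq:level}
|H(x(t))|\le C_0 .
\end{equation}
Choose $\Lambda$ so large that the following three statements hold.
\begin{itemize}
\item[(a)] $\Lambda U(a)>C_0$ and $\Lambda U(b)>C_0$.
\item[(b)] $|X^0_\varphi|\ge2$ when $r\notin(a'',b'')$.
\item[(c)] Inequality \eqref{eq:fast} holds when $r\in[a'',b'']$ and $|H(x)|\le C_0$.
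\end{itemize}
For (b) we use \eqref{eq:X0} and the fact that $U'\ne0$ there. For (c), note that $U$ has a negative maximum on $[a'',b'']$. So $|H|\le C_0$ forces $\sin(q\varphi/2)\to0$ as $\Lambda\to\infty$, and then $|X^0_r|\to\infty$ by \eqref{eq:X0}, while the right side of \eqref{eq:fast} is bounded independently of $\Lambda$ and $\varphi_0$.

Next choose $\varphi_0$ so small that $H>C_0$ when $\varphi\in\{\varphi_0,2\pi/q-\varphi_0\}$. Together with (a), this gives $H>C_0$ on $\partial\cK$. By \eqref{eq:level}, $x(t)$ cannot reach $\partial\cK$. By Lemma \ref{lem:stab}, the curves cannot reach the boundaries of their tubes. By continuity, the hypotheses of that lemma hold with $T=\nu^{-7/4}$.

\medskip\noindent\underline{Step 3: Conclusion.}
Statement (i) is clear from the form of $\bar\omega$. Statement (ii) follows from Lemma \ref{lem:stab}, \eqref{eq:Q} and $\bar X=X^0+O(\eps)$. For (iii), take $V^\eps=\nu^{-1}(G\bar\omega(x)-\psi_*)$. For $J\in\cJ$, the function $\nu^{-1}(G\omega[x,y]-\psi_*)$ is analytic up to $\eps=0$, where it equals $V^{\rm pt}+Sg$. Hence $V^\eps\to V^0$ with all derivatives. The remainder is exponentially small by the $L^1$ bound in Lemma \ref{lem:stab}.

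For (iv), note that $\sigma\in\Sigma$ exactly when $r\in[a'',b'']$, and that $r(0)=a'$. On a time interval where $\sigma\notin\Sigma$, (b) gives $|\dot\varphi|\ge\nu$, so the interval has length at most $2\pi/(q\nu)$. The last assertion is (c). \qed

\section{Resonant transport and instability}\label{sec:transport}

\subsection{Outline of the proof}

We use the solution of Proposition \ref{prop:key}. For a particle with $J\in\cJ$, let $\eta=\vartheta-\theta(t)$, regarded as a real number. Then
\begin{equation}\label{eq:particle}
\dot J=-\nu\,\partial_\eta V^\eps(x(t),J,\eta)+O(\nu^2),\qquad \dot\eta=\varpi(J)-\sigma(t)+O(\nu).
\end{equation}
By Proposition \ref{prop:key}(ii) and (iv), $\sigma$ crosses $\Sigma$ monotonically, back and forth, with speed comparable to $\nu$. We call each crossing a \emph{pass}. For $J_*\in\cJ$, the set of resonant times
\[
\mathcal T(J_*)=\{t:\sigma(t)=\varpi(J_*)\}
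\]
has one point in each pass. Its first point, and the gaps between consecutive points, lie between $c/\nu$ and $C/\nu$. Since $\varpi(\cJ)$ lies in the interior of $\Sigma$,
\begin{equation}\label{eq:detune}
|\varpi(J_*)-\sigma(t)|\ge c\nu\dist(t,\mathcal T(J_*)).
\end{equation}

Away from the resonant times $J$ is almost constant. Near each of them it jumps by an amount of order $\eps$ which depends on the phase $\eta$. Particles which receive different jumps have different angular velocities, so they take all phases before the next pass. Some of them can therefore be pushed outward again.

\subsection{Passage through resonance}

Below, $L$ is a large constant and $\eps$ is small depending on $L$. The constants $c$ and $C$ do not depend on $L$. Fix a compact interval $\cJ'$ in the interior of $\cJ$ which contains $[\rho_1^2/2,\rho_2^2/2]$ in its interior.

\begin{lemma}\label{lem:away}
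Let $J_*\in\cJ'$, and let $t'$ belong to a time interval on which $\dist(t,\mathcal T(J_*))\ge L/(2\eps)$. If $|J(t')-J_*|\le\eps$, then $|J(t)-J(t')|\le C\eps/L$ on this interval.
\end{lemma}

\begin{proof}
Let $P=\varpi(J)-\sigma$. While $|J-J_*|\le2\eps$, \eqref{eq:detune} gives $|P|\ge c\nu\dist(t,\mathcal T(J_*))\ge cL\eps$ for large $L$. By \eqref{eq:particle}, $\dot P=O(\nu)$ and $\frac d{dt}V^\eps=P\,\partial_\eta V^\eps+O(\nu)$. Since $P$ is bounded,
\[
\dot J=-\nu\frac d{dt}\Big(\frac{V^\eps}P\Big)+O\Big(\frac{\nu^2}{P^2}\Big).
\]
Both terms integrate to $O(\eps/L)$. For large $L$, this also maintains the bound $|J-J_*|\le2\eps$.
\end{proof}

\begin{lemma}\label{lem:cross}
There is $\delta_0\in(0,1]$ such that for each large $L$ there is $\Xi=\Xi(L)$ with the following property. Let $J_*\in\cJ'$ and $t_*\in\mathcal T(J_*)$, with $t_*+L/\eps\le\nu^{-7/4}$. At time $t_*-L/\eps$, consider a continuous path of particles on which $|J-J_*|\le\delta_0\eps/2$ and $\max\eta-\min\eta=\Xi$. Then at time $t_*+L/\eps$ this path satisfies
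\[
\min J\le J_*+\tfrac34\delta_0\eps,\qquad \max J\ge J_*+\tfrac54\delta_0\eps,
\]
and $\max\eta-\min\eta$ is bounded by a constant depending on $L$ but not on $\eps$.
\end{lemma}

\begin{proof}
Put $\tau=\eps(t-t_*)$ and $\mathsf y=(J-J_*)/\eps$. Write $V=V^0(x(t_*),J_*,\cdot)$, $\mathsf c=\mathsf c(x(t_*))$ and $\varpi'=\varpi'(J_*)$. By \eqref{eq:particle} and Proposition \ref{prop:key}(ii), on $|\tau|\le L$ each particle differs by $o(1)$, uniformly as $\eps\to0$, from the solution of
\[
\frac{d\mathsf y}{d\tau}=-V'(\eta),\qquad \frac{d\eta}{d\tau}=p:=\varpi'\mathsf y-\mathsf c\tau
\]
with the same data at $\tau=-L$. This gives the last assertion, and it suffices to study the limit system.

Let $\mathcal U(\eta)=\mathsf c\eta+\varpi'V(\eta)$. Then $dp/d\tau=-\mathcal U'(\eta)$, and $e=p^2/2+\mathcal U(\eta)$ is conserved. By \eqref{eq:fast}, $|\mathcal U'|\ge|\mathsf c|/2\ge1/2$. So $\mathcal U$ is a diffeomorphism of $\R$ and $p$ is monotone. Using $p$ as the variable of integration, we get
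\[
\mathsf y(L)-\mathsf y(-L)=\int_{p(-L)}^{p(L)}\mathcal F(e-p^2/2)\,dp,\qquad \mathcal F:=\frac{V'}{\mathcal U'}\circ\mathcal U^{-1}.
\]
The function $\mathcal F$ has period $2\pi|\mathsf c|$ and has the bounded primitive $V\circ\mathcal U^{-1}$. Integration by parts shows that the integral of $\mathcal F(e-p^2/2)$ over any interval is bounded, and is $O(1/p_0)$ over any interval in $\{|p|\ge p_0\}$. Thus $\mathsf y(L)=O(1)$, $p(\pm L)=\mp\mathsf cL+O(1)$, and
\[
\mathsf y(L)-\mathsf y(-L)=\Delta(e)+O(1/L),\qquad \Delta(e):=-\operatorname{sgn}\mathsf c\int_\R\mathcal F(e-p^2/2)\,dp .
\]

The function $\mathcal F$ has mean zero, and it is not identically zero by Lemma \ref{lem:nonconst}. The Fourier coefficient of $\Delta$ at a frequency $\mathsf k\ne0$ is, up to sign, that of $\mathcal F$ multiplied by the Fresnel integral $\int_\R e^{-i\mathsf kp^2/2}dp\ne0$. So $\Delta$ is a nonzero periodic function of mean zero. In particular it has a zero and a positive maximum. It depends continuously on $(x(t_*),J_*)$, which ranges over a subset of the compact set of points of $\cK\times\cJ'$ satisfying \eqref{eq:fast}. Hence $\max\Delta\ge2\delta_0$ for some fixed $\delta_0\in(0,1]$.

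Along the given path, $p(-L)^2/2$ varies by $O(L)$, while $\mathcal U(\eta)$ varies by at least $\Xi/2$. If $\Xi$ is a large multiple of $L$, then $e$ covers a full period of $\Delta$. Therefore one particle has $\mathsf y(L)\le\delta_0/2+C/L$, and another has $\mathsf y(L)\ge3\delta_0/2-C/L$. The lemma follows for large $L$ and small $\eps$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:transport}}

Fix $L$ so large that both lemmas apply and the bound in Lemma \ref{lem:away} is at most $\delta_0\eps/8$. Let $J_0=\min\cJ'$ and $J_n=J_0+n\delta_0\eps$. For $J_n\in\cJ'$, let $t_n$ be the point of $\mathcal T(J_n)$ in the $(n+1)$st pass. There are $O(1/\eps)$ such indices, so $t_n\le C\eps^{-3}$, which is much less than $\nu^{-7/4}=\eps^{-7/2}$. We prove the following by induction, as long as $J_n\in\cJ'$.

\medskip
\noindent\textbf{Claim.} There is a continuous path of particles, all lying on the circle $J=J_0$ at time $t_0-L/\eps$, which at time $t_n-L/\eps$ satisfies $|J-J_n|\le\delta_0\eps/2$ and $\max\eta-\min\eta=\Xi$.
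\medskip

For $n=0$, take a path which winds along that circle through the angle $\Xi$. Assume the claim for $n$. By Lemma \ref{lem:cross}, at time $t_n+L/\eps$ there is a subpath on which $|J-J_{n+1}|\le\delta_0\eps/4$ and whose endpoints have $J=J_{n+1}\pm\delta_0\eps/4$. The values of $\eta$ at these endpoints differ by a quantity bounded independently of $\eps$.

The point of $\mathcal T(J_{n+1})$ in the same pass as $t_n$ is within $C/\eps$ of $t_n$. So, if $L$ was chosen large enough, Lemma \ref{lem:away} applies with $J_*=J_{n+1}$ on $[t_n+L/\eps,\,t_{n+1}-L/\eps]$. Throughout this interval, the subpath satisfies $|J-J_{n+1}|\le3\delta_0\eps/8$, and the values of $J$ at its endpoints differ by at least $\delta_0\eps/4$. The length of the interval is comparable to $1/\nu$. By \eqref{eq:particle} and $\varpi'\ne0$, the difference of $\eta$ between the endpoints changes by at least $c\delta_0/\eps-C$. For small $\eps$ it therefore exceeds $\Xi$ in absolute value at time $t_{n+1}-L/\eps$. Shortening the subpath proves the claim for $n+1$.

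Take any particle on the path given by the last index $n$. At time $t_n-L/\eps$ it has $J\ge\max\cJ'-2\eps>\rho_2^2/2$. By Lemma \ref{lem:away} on $[0,t_0-L/\eps]$, at time $0$ it has $J\le J_0+\eps<\rho_1^2/2$. The required properties of $\omega_0=\omega(0)$ follow from Proposition \ref{prop:key}(i) for small $\eps$, since $m$ divides $q$. \qed

\subsection{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}

The particle just found carries no vorticity. We attach vorticity to it, and pass to a single smooth patch, by a weak approximation on the now fixed time interval.

\begin{lemma}\label{lem:patch}
Let $0\le\omega_0\le1$ be $m$-fold symmetric and supported in $B_{r'}$. Suppose that the trajectory from some $z_0\in B_{r'}$ satisfies $|z(T)|>R$. Let $A_*$ be a bounded measurable set with $\|\omega_0-\mathbf 1_{A_*}\|_{L^1}<\delta$. Then there is an $m$-fold symmetric, simply connected domain $A_0\subset B_{r'}$ with $C^\infty$ boundary such that $\|\mathbf 1_{A_0}-\mathbf 1_{A_*}\|_{L^1}<\delta$ and $A(T)\not\subset B_R$.
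\end{lemma}

\begin{proof}
Let $f$ be a smooth $m$-fold symmetric function with values in $(0,1)$, close to $\omega_0$ in $L^1(B_{r'})$. For a large multiple $n$ of $m$, put $\vartheta_l=\arg z_0+2\pi l/n$ and consider
\[
B_{1/n}\cup\bigcup_{l=1}^n\Big\{\rho e^{i\vartheta}:\ 0<\rho<r'-\tfrac1n,\ \ |\vartheta-\vartheta_l|<\tfrac\pi nf(\rho e^{i\vartheta_l})\Big\}.
\]
This is a disc with $n$ disjoint arms. It is $m$-fold symmetric and simply connected, and it contains $z_0$. Its indicator function converges weak-$*$ to $f\mathbf 1_{B_{r'}}$ as $n\to\infty$. Rounding the corners symmetrically and taking a diagonal sequence, we obtain smooth domains $A^n\subset B_{r'}$ with the same properties and with $\mathbf 1_{A^n}\to\omega_0$ weak-$*$. On functions $w$ with values in $[0,1]$, the quantity $\|w-\mathbf 1_{A_*}\|_{L^1}$ is affine in $w$. Hence $\|\mathbf 1_{A^n}-\mathbf 1_{A_*}\|_{L^1}\to\|\omega_0-\mathbf 1_{A_*}\|_{L^1}$. By Lemma \ref{lem:weak}, $A_0=A^n$ works for large $n$.
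\end{proof}

In the following proofs, $h>0$ is a small parameter.

\begin{proof}[Proof of Theorem \ref{thm:A}]
We may assume that $R>1$. Put $r_h=\max(r_1,h)$ and
\[
\omega_*=(1-h)(\mathbf 1_{B_{1-h}}-\mathbf 1_{B_{r_h}}),\qquad \gamma_+=h,\qquad\gamma_-=-(1-h).
\]
For $r_h<r<1-h$ we have $2\Omega=(1-h)(1-r_h^2/r^2)$ and $s=(1-h)r_h^2/r^2$. Since $\Omega$ increases on this interval, \eqref{H2} holds there. Condition \eqref{H1} reads $r_h^2/r^2<s_\sharp$. Thus every compact subinterval of $((1+\sqrt2)r_h,\,1-h)$ is admissible. On this interval $2\Omega$ takes all values between $(1-h)(1-s_\sharp)$ and $2\Omega(1-h)$.

For $\rho>1-h$ we have $2\Omega(\rho)=(1-h)((1-h)^2-r_h^2)/\rho^2$. This lies in the same range exactly when
\[
1-h<\rho<r_\sharp\sqrt{(1-h)^2-r_h^2}.
\]
So for small $h$, Proposition \ref{prop:transport} applies with $\rho_1=1-h/2$ and $\rho_2=R$. It gives $\omega_0$ with values in $\{0,1-h,1\}$, supported in $B_1$, and with $\|\omega_0-\mathbf 1_{A_*}\|_{L^1}=O(h)$. Lemma \ref{lem:patch} with $r'=1$ completes the proof.
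\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Both parts use the same construction. Let $\omega_1\ge0$ be a nonincreasing step vortex with central value $c_1>0$ and angular velocity $\Omega_1$. Let $M\ge c_1$, and suppose that $\supp\omega_1\subset B_{\rho_1}$ and
\begin{equation}\label{eq:start}
2\Omega_1(\rho_1)<s_\sharp M .
\end{equation}
We may assume that $R>\rho_1$. Let $\omega_*$ equal $h$ on the annulus $h^2<|z|<h$ and equal $\omega_1$ elsewhere. Take $\gamma_+=M-h$ and $\gamma_-=-h$. In this annulus,
\[
2\Omega(r)=h+(c_1-h)h^4/r^2,\qquad s(r)=-(2\Omega(r)-h).
\]
So $\Omega$ decreases from $c_1/2$ to $\Omega(h)=O(h)$, and \eqref{H1} holds wherever $2\Omega<s_\sharp M$.

The function $\Omega_1$ is nonincreasing, and strictly decreasing outside $\supp\omega_1$. By \eqref{eq:start}, we can fix $\sigma_1>\Omega_1(\rho_1)$ which is smaller than $s_\sharp M/2$, than $c_1/2$, and than the values of $\Omega_1$ at all the interfaces of $\omega_1$. Fix also $0<\sigma_2<\Omega_1(R)$. For small $h$, let $[a,b]\subset(h^2,h)$ be the interval on which $\sigma_2\le\Omega\le\sigma_1$.

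The only interface of $\omega_*$ with $\gamma_j<0$ is $|z|=h$, and $\Omega(h)<\sigma_2$. At every other interface $\Omega>\sigma_1$, because $\Omega(h^2)=c_1/2$ and $\Omega\to\Omega_1$ at each fixed radius as $h\to0$. Hence $[a,b]$ is admissible, and $\Omega([\rho_1,R])\subset(\sigma_2,\sigma_1)$. Proposition \ref{prop:transport} now gives an $m$-fold symmetric $\omega_2$ with $0\le\omega_2\le M$, supported in $B_{\rho_1}$ and arbitrarily close to $\omega_1$ in $L^1$. It also gives a point $z_0\in B_{\rho_1}$ whose trajectory satisfies $|z(T)|>R$.

\smallskip
(i) Take $\omega_1=\mathbf 1_{B_1}$, $M=1$ and $\rho_1=r'$. Then $2\Omega_1(\rho_1)=(r')^{-2}<s_\sharp$, which is \eqref{eq:start}. Apply Lemma \ref{lem:patch} to $\omega_2$, with $A_*=B_1$.

\smallskip
(ii) Let $M$ be the upper bound in the statement. Choose a nonincreasing step vortex $0\le\omega_1\le\omega_\circ$, compactly supported in $B_1$, with $\|\omega_1-\omega_\circ\|_{L^1}<\delta/2$. Since $6s_\sharp>1$, for $\rho_1<1$ close to $1$ we have
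\[
2\Omega_1(\rho_1)\le\frac1{\pi\rho_1^2}\int\omega_\circ\le\frac M{6\rho_1^2}<s_\sharp M .
\]
So we obtain $\omega_2$ as above, with $\|\omega_2-\omega_\circ\|_{L^1}<\delta$. Let $\omega_2^n$ be radial mollifications of $\omega_2$ at scale $1/n$, and let $\phi\in C_c^\infty(B_1)$ be radial, with $0\le\phi\le M$ and $\phi(z_0)>0$. For large $n$, the function
\[
\omega_0=\Big(1-\frac1n\Big)\omega_2^n+\frac1n\phi
\]
belongs to $C_c^\infty(B_1)$, is $m$-fold symmetric, takes values in $[0,M]$, and is within $\delta$ of $\omega_\circ$ in $L^1$. It is positive at $z_0$. By Lemma \ref{lem:weak}, for large $n$ the trajectory from $z_0$ lies outside $B_R$ at time $T$. Hence $\supp\omega(T)\not\subset B_R$.
\end{proof}

\end{document}
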